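\documentclass[a4paper,11pt,oneside]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\newtheorem{corstar}[thmstar]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}\newtheorem*{remark}{Remark}}

\newcommand{\B}{\operatorname{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\actson}{\curvearrowright}
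\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\cb}{_{\mathrm{cb}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\SO}{\operatorname{SO}}

\begin{document}

\begin{center}
{\LARGE\bf Rigidity for crossed products of amenable factors\\[0.5ex] by locally compact groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We classify the crossed products of amenable factors by strictly outer actions of a large class of locally compact groups. The class contains the center-free simple Lie groups of real rank one, the automorphism groups of regular trees of degree at least three, and their finite products. The crossed product determines the group, and it determines the action up to stable cocycle conjugacy. The Lie groups are even determined among all locally compact groups with trivial amenable radical. We deduce that the Schlichting completion, an orbit equivalence invariant found by Houdayer and Raum, is a von Neumann algebra invariant. This answers a question of Meesschaert and extends his rigidity theorem for Baumslag-Solitar groups to their direct products.
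\end{abstract}

\section*{Introduction}

An action of a locally compact group $G$ on a von Neumann algebra $B$ gives rise to the \emph{crossed product} $B\rtimes G$, a construction going back to Murray and von Neumann \cite{MvN36}. We are interested in how much of the group and of the action can be read off from this single von Neumann algebra. The action is called \emph{strictly outer} if $B'\cap(B\rtimes G)=\C1$. Every second countable locally compact group has a strictly outer action on the hyperfinite II$_1$ factor $R$, see \cite{Va05}.

When $G$ is amenable, so is $R\rtimes G$, and by \cite{Co76} almost all information is lost. For countable groups, the first rigidity theorems for $R\rtimes G$ were proven in \cite{IPP08}. By the work of Popa and Vaes \cite{PV14a,PV14b}, the group can be recovered for arbitrary outer actions of free groups, and of hyperbolic groups with trivial amenable radical. For nondiscrete groups, Brothier, Deprez and Vaes \cite{BDV18} treated free actions on probability spaces. They proved uniqueness of the Cartan subalgebra for rank one Lie groups, and they recovered irreducible actions of products of such groups. These results all locate a subalgebra that is the range of a normal conditional expectation. For nondiscrete $G$, the subalgebra $R\subset R\rtimes G$ has no such expectation. As far as we know, it was open whether $R\rtimes\SO_0(2,1)$ can be isomorphic with $R\rtimes\SO_0(3,1)$.

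Nondiscrete groups also occur in the study of countable groups. Let $\Lambda<\Gamma$ be an almost normal subgroup. The closures $G$ and $K$ of $\Gamma$ and $\Lambda$ in the permutation group of $\Gamma/\Lambda$ form the \emph{Schlichting completion} $(G,K)$. Extending work of Kida \cite{Ki14}, Houdayer and Raum \cite{HR15} showed that for a free probability measure preserving action that is aperiodic on $\Lambda$, the inclusion of the two orbit equivalence relations determines the completion. They deduced an orbit equivalence rigidity theorem for products of the Baumslag-Solitar groups $\BS(n,m)=\langle a,b\mid ba^nb^{-1}=a^m\rangle$. Meesschaert \cite{Me15} proved the von Neumann algebra version of that theorem for a single Baumslag-Solitar group. He asked whether the invariant of Houdayer and Raum itself carries over to II$_1$ factors.

We solve both problems by one theorem. Denote by $\cC$ the class of second countable locally compact groups that are weakly amenable and properly proximal (see Section \ref{sec.class}), and that have no nontrivial compact normal subgroup and no nontrivial abelian normal subgroup. This class is closed under finite products. It contains every nontrivial locally compact hyperbolic group with trivial amenable radical. Examples are the connected simple Lie groups of real rank one with trivial center, the groups $\operatorname{PGL}_2(\mathbb{Q}_p)$, and the completions of the nonamenable Baumslag-Solitar groups.

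We call two von Neumann algebras or inclusions \emph{stably isomorphic}, and two actions \emph{stably cocycle conjugate}, if they become isomorphic, resp.\ cocycle conjugate, after tensoring with $\B(\ell^2(\N))$. Given an action $H\actson C$ and a continuous homomorphism $\delta:H\to G$, put
\[\Ind_\delta(C):=(C\ovt L^\infty(G))\rtimes H,\]
where $H$ acts on $G$ by left translation. Right translation defines an action $G\actson\Ind_\delta(C)$. Our main result is the following. The factors in it may be of any type.

\begin{thmstar}\label{thm.A}
Let $G\in\cC$ and let $H$ be any second countable locally compact group. Let $G\actson B$ and $H\actson C$ be strictly outer actions on amenable factors.
\begin{enumerate}
\item The crossed products $B\rtimes G$ and $C\rtimes H$ are stably isomorphic if and only if there is a continuous homomorphism $\delta:H\to G$ with dense range such that $G\actson B$ is stably cocycle conjugate with $G\actson\Ind_\delta(C)$.
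\item If also $H\in\cC$, the crossed products are stably isomorphic if and only if there is an isomorphism of topological groups $H\cong G$ under which the two actions are stably cocycle conjugate.
\end{enumerate}
\end{thmstar}

So the factors $R\rtimes\SO_0(n,1)$, $n\geq2$, and $R\rtimes\operatorname{PGL}_2(\mathbb{Q}_p)$, $p$ prime, are pairwise nonisomorphic, whichever strictly outer actions are used. For Lie groups we get superrigidity.

\begin{corstar}\label{cor.B}
In the setting of Theorem \ref{thm.A}, let $G$ be a finite product of connected simple Lie groups of real rank one with trivial center. If $B\rtimes G$ and $C\rtimes H$ are stably isomorphic, then the quotient of $H$ by its amenable radical is isomorphic with $G$. If that radical is trivial, the actions are moreover stably cocycle conjugate.
\end{corstar}

We now return to an almost normal subgroup $\Lambda$ of a countable group $\Gamma$. We call an action of $\Gamma$ on a von Neumann algebra $P$ \emph{$\Lambda$-aperiodic} if $(P\rtimes\Lambda_0)'\cap(P\rtimes\Gamma)=\C1$ for every finite intersection $\Lambda_0$ of conjugates of $\Lambda$. This holds for essentially free nonsingular actions for which all finite index subgroups of $\Lambda$ are ergodic. For $\langle a\rangle<\BS(n,m)$, it is the irreducibility hypothesis of \cite{Me15}. The next theorem answers Meesschaert's question.

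\begin{thmstar}\label{thm.C}
For $i\in\{1,2\}$, let $\Lambda_i<\Gamma_i$ be an almost normal subgroup with Schlichting completion $(G_i,K_i)$ and let $\Gamma_i\actson P_i$ be a $\Lambda_i$-aperiodic action.
\begin{enumerate}
\item Assume that $G_1$ has no nontrivial abelian normal subgroup. If the inclusions $P_i\rtimes\Lambda_i\subset P_i\rtimes\Gamma_i$ are stably isomorphic, then $(G_1,K_1)\cong(G_2,K_2)$.
\item Assume that $P_i$ and $\Lambda_i$ are amenable and that $G_i\in\cC$, for both $i$. The factors $P_i\rtimes\Gamma_i$ are stably isomorphic if and only if there is an isomorphism $G_1\cong G_2$ under which the actions $G_i\actson(P_i\ovt L^\infty(G_i))\rtimes\Gamma_i$ are stably cocycle conjugate.
\end{enumerate}
\end{thmstar}

In particular, the main theorem of \cite{HR15} holds in full for von Neumann algebras. The case $k=l=1$ of the following corollary, for trace preserving actions on diffuse algebras, is the main theorem of \cite{Me15}.

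\begin{corstar}\label{cor.D}
Let $\Gamma=\prod_{i=1}^k\BS(n_i,m_i)$ and $\Gamma'=\prod_{j=1}^l\BS(n'_j,m'_j)$, where $2\leq n_i\leq|m_i|$ and $2\leq n'_j\leq|m'_j|$. Let $\Gamma\actson P$ and $\Gamma'\actson P'$ be actions on amenable von Neumann algebras, each aperiodic for the product of the subgroups $\langle a\rangle$. If the crossed products are stably isomorphic, then $k=l$ and, after a permutation,
\begin{itemize}
\item $n_i=n'_i$ and $|m_i|=|m'_i|$ for all $i$;
\item $m_i=m'_i$ whenever $n_i\neq|m_i|$.
\end{itemize}
\end{corstar}
\begin{proof}
The completion of $\BS(n,m)$ is its closure in the automorphism group of its Bass-Serre tree. It is vertex transitive and fixes no end, so it is hyperbolic with trivial amenable radical and belongs to $\cC$. The completion of a product is the product of the completions. By Theorem \ref{thm.C}, the completions of $\Gamma$ and $\Gamma'$ are isomorphic. By \cite[Theorem B]{HR15}, such an isomorphism forces the stated equalities.
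\end{proof}

\begin{remark}
Our method needs weak amenability, so Theorem \ref{thm.A} does not cover simple Lie groups of higher rank. We also do not decide whether the crossed products in Corollary \ref{cor.D} have a unique Cartan subalgebra, which is the other problem raised in \cite{Me15}.
\end{remark}

The proof of Theorem \ref{thm.A} has two parts. Suppose that $M=B\rtimes G=C\rtimes H$. Every unitary representation of $G$ or $H$ defines an $M$-$M$-bimodule.

In Section \ref{sec.inter} we show that the bimodule of the regular representation of $G$ contains a bimodule coming from $H$. We use the weak compactness method of Ozawa and Popa \cite{OP10} in the form developed in \cite{PV14a,BDV18}, the norm minimizing argument of Ozawa \cite{Oz12}, and proper proximality as in \cite{BIP21}. The new point is that we need neither a trace nor a conditional expectation. The algebras $M$ and $C\op$ together act irreducibly on $L^2(M)$. This gives a type I factor in a suitable bidual, and a pure state takes over the role of the trace.

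In Section \ref{sec.recover} we recover the group. The bimodules coming from $G$ now have two symmetries, one from $G$ and one from $H$. Their ratio is supported on an abelian normal subgroup of $G$, so they agree, and this produces $\delta$. For finite groups, this comparison of symmetries underlies the classification of isocategorical groups \cite{EG01,Da01,IK02}, and the finite case of Theorem \ref{thm.C}.(1) follows from Izumi's work \cite{Iz02}. The unitary $\cG$ in our proof is a Galois unitary as in \cite{DC11}.

\section{Preliminaries}

All groups are locally compact and second countable, and unitary representations are continuous and separable. Von Neumann algebras have a separable predual, except for a bidual and its corners in Section \ref{sec.inter}. We write $x\op$ for right multiplication by $x\in M$ on $L^2(M)$.

\subsection{Crossed products}

Denote by $\lambda$ and $\rho$ the left and right regular representation of $G$. For a unitary representation $\pi$ on $\cK_\pi$, let $W_\pi\in L^\infty(G)\ovt\B(\cK_\pi)$ be the function $g\mapsto\pi(g)$. Then
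\[W_\pi(\lambda_g\ot1)W_\pi^*=\lambda_g\ot\pi(g).\]
We put $W:=W_\lambda$ and $\Delta(x):=W(x\ot1)W^*$ for $x\in L(G)$. By \cite{Ey64}, the unitaries $x\in L(G)$ with $\Delta(x)=x\ot x$ are exactly the $\lambda_g$, and $g\mapsto\lambda_g$ is a homeomorphism onto its range.

Let $M=B\rtimes G$, with canonical unitaries $u_g$. We use the following standard facts, see \cite{Ha78,NT79}.

\begin{itemize}
\item[(P1)] If $B$ is represented normally on $\cK$ and the action is implemented by a unitary representation $U$, then $b\mapsto b\ot1$, $u_g\mapsto U_g\ot\lambda_g$ is a normal representation of $M$. It is faithful if the representation of $B$ is. For every $\pi$, there is a normal $*$-homomorphism
\[\Phi_\pi:M\to M\ovt\B(\cK_\pi),\qquad\Phi_\pi(bu_g)=bu_g\ot\pi(g).\]
We call $\Phi:=\Phi_\lambda$ the \emph{dual coaction}. We have $B=\{x\in M\mid\Phi(x)=x\ot1\}$.

\item[(P2)] We have $L^2(M)=L^2(G,L^2(B))$, on which $L^\infty(G)$ acts by multiplication. It commutes with $B$, with $B\op$, and with the canonical implementation of any automorphism of $M$ that preserves $B$ and fixes all $u_g$. Conjugation by $u_g$ and by $(u_g^*)\op$ sends $f$ to $f(g^{-1}\,\cdot\,)$ and $f(\,\cdot\,g)$, respectively. Also, $(B\op)'=M\vee L^\infty(G)\cong(B\ovt L^\infty(G))\rtimes G$.

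\item[(P3)] Let $N=C\rtimes H$, with canonical unitaries $v_h$, and let $\delta:H\to G$ be a continuous homomorphism. Put $\Phi^\delta(cv_h):=cv_h\ot\lambda_{\delta(h)}$. Then
\[\Ind_\delta(C)=\Phi^\delta(N)\vee(1\ot L^\infty(G)),\]
with $G$ acting by $\Ad(1\ot\rho_g)$. We have $\Ind_\delta(C)\rtimes G=N\ovt\B(L^2(G))$, with canonical unitaries $1\ot\rho_g$. If $\delta$ is an isomorphism, then $\Ind_\delta(C)\cong C\ovt\B(L^2(G))$, and the action of $G$ is stably cocycle conjugate with the given action on $C$.
\end{itemize}

\begin{lemma}\label{lem.relcom}
Let $H\actson C$ be strictly outer and $H\actson X$ a nonsingular action. The relative commutant of $C$ in $(C\ovt L^\infty(X))\rtimes H$ is $L^\infty(X)$. In particular, $C'\cap(C\op)'=L^\infty(H)$ on $L^2(C\rtimes H)$.
\end{lemma}
\begin{proof}
The algebra is contained in $(C\ovt\B(L^2(X)))\rtimes H\cong(C\rtimes H)\ovt\B(L^2(X))$. There the relative commutant of $C$ is $1\ot\B(L^2(X))$, which is fixed by the dual coaction. So the relative commutant we look for is contained in $C\ovt L^\infty(X)$, and $C$ is a factor. The last statement follows from (P2).
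\end{proof}

\subsection{Bimodules from unitary representations}

Let $M=B\rtimes G$. We denote by $\cH^G_\pi$ the Hilbert space $L^2(M)\ot\cK_\pi$ with the $M$-$M$-bimodule structure $x\cdot\xi\cdot y=\Phi_\pi(x)(y\op\ot1)\xi$.

\begin{lemma}\label{lem.bim}
We have $\cH^G_\pi\ot_M\cH^G_{\pi'}\cong\cH^G_{\pi\ot\pi'}$ and $\overline{\cH^G_\pi}\cong\cH^G_{\overline\pi}$. If the action is strictly outer, the $M$-$M$-bimodular operators $\cH^G_\pi\to\cH^G_{\pi'}$ are exactly the $1\ot T$ with $T\in\Hom_G(\pi,\pi')$.
\end{lemma}
\begin{proof}
The first isomorphism follows from $(\Phi_\pi\ot\id)\Phi_{\pi'}=\Phi_{\pi\ot\pi'}$. Next, view $W_\pi^*$ as a unitary on $\cH^G_\pi$, using (P2). It transforms the left action of $x$ into $x\ot1$, and the right action of $b$ and $u_g$ into $b\op\ot1$ and $u_g\op\ot\pi(g)^*$. The contragredient of this bimodule is $\cH^G_{\overline\pi}$. Finally, a right $M$-modular operator belongs to $M\ovt\B(\cK_\pi,\cK_{\pi'})$. If it commutes with $B\ot1$, it has the form $1\ot T$. Commuting with the action of the $u_g$ then means that $T$ is an intertwiner.
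\end{proof}

\subsection{Weak amenability and proper proximality}\label{sec.class}

The group $G$ is \emph{weakly amenable} if there is a net $\eta_j\in L(G)_*$ such that the maps $m_j:=(\id\ot\eta_j)\Delta$ satisfy $\sup_j\|m_j\|\cb<\infty$ and $(\id\ot m_j)(x)\to x$ strongly, for every Hilbert space $\cK$ and every $x\in\B(\cK)\ovt L(G)$. See \cite{CH89} and \cite[Section 2]{BDV18}. Weak amenability passes to finite products.

Define the C$^*$-algebra
\[\cS(G):=\{f\in C_b(G)\mid f(\,\cdot\,g)-f\in C_0(G)\text{ for all }g\in G\}.\]
We call $G$ \emph{properly proximal} if $\cS(G)$ has no state that is invariant under left translation. This is a locally compact version of the notion introduced in \cite{BIP21}. It forces $G$ to be nonamenable.

Following \cite{BDV18}, $G$ has \emph{property (S)} if there is a continuous map $\eta$ from $G$ to the probability densities in $L^1(G)$ such that $\|\eta(gkh)-g\cdot\eta(k)\|_1\to0$ as $k\to\infty$, uniformly for $g,h$ in compact sets. Rank one simple Lie groups with finite center and, more generally, locally compact hyperbolic groups are weakly amenable and have property (S), see \cite[Examples D]{BDV18}. So the next lemma justifies the statements about $\cC$ in the introduction.

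\begin{lemma}
Nonamenable groups with property (S) are properly proximal. A product of two properly proximal groups is properly proximal.
\end{lemma}
\begin{proof}
Let $G$ be noncompact and let $\mu$ be a left invariant state on $\cS(G)$. A function with compact support has infinitely many translates with disjoint supports, so $\mu$ vanishes on $C_0(G)$.

Assume property (S). For $f\in L^\infty(G)$, the function $\tilde f(k)=\int f\,\eta(k)$ belongs to $\cS(G)$, and $f\mapsto\tilde f$ is left equivariant modulo $C_0(G)$. So $f\mapsto\mu(\tilde f)$ is an invariant mean and $G$ is amenable.

Now let $G=G_1\times G_2$. Choose proper continuous length functions $\ell_i$ on $G_i$ and put $\phi_i:=\ell_i/(1+\ell_1+\ell_2)$. Modulo $C_0(G)$, the functions $\phi_i$ are left and right invariant and have sum $1$. So $\mu(\phi_i)>0$ for some $i$. For $f\in\cS(G_i)$ we have $\phi_if\in\cS(G)$, because $\phi_i$ tends to zero when we go to infinity with a bounded $i$-th coordinate. Then $f\mapsto\mu(\phi_if)/\mu(\phi_i)$ is a left invariant state on $\cS(G_i)$.
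\end{proof}

\subsection{Almost normal subgroups}

Let $\Lambda<\Gamma$ be almost normal, with completion $(G,K)$ and canonical homomorphism $\iota:\Gamma\to G$. The range of $\iota$ is dense, $K$ is a compact open subgroup and $\Lambda=\iota^{-1}(K)$. The finite intersections of conjugates of $K$ form a neighborhood basis of the identity. In particular, $K$ contains no nontrivial normal subgroup of $G$.

\begin{lemma}\label{lem.hecke}
Let $\Gamma\actson P$ be $\Lambda$-aperiodic and put $B:=\Ind_\iota(P)$. Then $G\actson B$ is strictly outer, and the inclusion $B\rtimes K\subset B\rtimes G$ is stably isomorphic with $P\rtimes\Lambda\subset P\rtimes\Gamma$. If $P$ and $\Lambda$ are amenable, so is $B$.
\end{lemma}
\begin{proof}
Write $N:=P\rtimes\Gamma$, so that $B\rtimes G=N\ovt\B(L^2(G))$. An element of $B'\cap(B\rtimes G)$ is a bounded function $F:G\to P'\cap N$ such that $F(\iota(\gamma)g)=v_\gamma F(g)v_\gamma^*$ a.e., for all $\gamma\in\Gamma$. Let $L$ be a finite intersection of conjugates of $K$ and let $F_L(g)$ be the average of $F$ over $gL$. Then $F_L(g)$ commutes with $P\rtimes\iota^{-1}(gLg^{-1})$, so it is a scalar. Letting $L$ shrink, we see that $F$ is scalar valued. Being invariant under the dense subgroup $\iota(\Gamma)$, it is constant.

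The projections $1\ot1_{gK}$, $gK\in G/K$, have sum $1$ and are equivalent in $B$. Compression by $1\ot1_K$ turns $B\rtimes K\subset B\rtimes G$ into $(P\rtimes\Lambda)\ovt\B(L^2(K))\subset N\ovt\B(L^2(K))$. This proves the second statement.

In the same way, for an open subgroup $L<K$, the algebra $\Phi^\iota(N)\vee(1\ot\ell^\infty(G/L))$ is stably isomorphic with $P\rtimes\iota^{-1}(L)$. These algebras form a directed family generating $B$, and the last statement follows.
\end{proof}

\section{Intertwining without a conditional expectation}\label{sec.inter}

This section contains the analytic part of the proof. For a countable group $G$ and a II$_1$ factor $M$, the conclusion of the following theorem says that $C\prec_MB$ in the sense of Popa.

\begin{theorem}\label{thm.inter}
Let $M=B\rtimes G=C\rtimes H$, where both actions are strictly outer. Assume that $G$ is weakly amenable and properly proximal and that $C$ is amenable. Then there is a nonzero bounded $C$-$M$-bimodular operator $L^2(M)\to\cH^G_\lambda$.
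\end{theorem}
\begin{proof}
Write $\cH:=L^2(M)$. Denote the canonical unitaries by $u_g$ and $v_h$, and put $w_h:=(v_h^*)\op$. Let $D_0\subset\B(\cH)$ be the C$^*$-algebra generated by $B$ and $C\op$, and let $D:=D_0''$. The group $G$ acts on $D$ by $\Ad u_g$. On $\cH\ot L^2(G)$, define
\[\cN_0:=C^*\bigl(\Phi(M),\,C\op\ot1\bigr)\quad\text{and}\quad\cN:=\cN_0''.\]
By (P1), we have $\cN=D\rtimes G$, with canonical unitaries $\Phi(u_g)$. We identify $D$ with $D\ot1$. The automorphisms $\beta_h:=\Ad(w_h\ot1)$ of $\cN$ preserve $\cN_0$ and $D$, and they fix $\Phi(M)$ pointwise.

Since $C$ is amenable, the product map $M\ot_{\rm alg}C\op\to\B(\cH)$ is continuous for the minimal C$^*$-norm \cite{Co76,EL77}. Since $M$ is a factor, $M\ot_{\rm alg}C\op$ embeds into $\cN_0$, so the norm of $\cN_0$ dominates the minimal norm. We obtain a $*$-representation
\[\Theta:\cN_0\to\B(\cH),\qquad\Theta\bigl(\Phi(x)(c\op\ot1)\bigr)=xc\op.\]
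It is irreducible because $C'\cap M=\C1$, and $\Theta\circ\beta_h=\Ad w_h\circ\Theta$.

Fix a unit vector $\zeta\in\cH$. By Kadison's transitivity theorem, there are unitaries $a_h\in\cN_0$ with $\Theta(a_h)\zeta=w_h^*\zeta$.

\medskip
\noindent\textbf{Claim 1.} \emph{There is a state $\omega$ on $\cN$ such that $\omega(x)=\langle\Theta(x)\zeta,\zeta\rangle$ for $x\in\cN_0$ and $\omega\circ\beta_h=\omega(a_h^*\,\cdot\,a_h)$ for $h\in H$.}
\medskip

Let $\cF$ be the convex set of completely bounded maps $\Psi:\cN\to\B(\cH)$ that extend $\Theta$, are $C\op$-bimodular and satisfy $\Psi\circ\beta_h=\Ad w_h\circ\Psi$ for all $h$. We first check that $\cF\neq\emptyset$. Take $\eta_j$ and $m_j$ as in Section \ref{sec.class}. The slice maps $\Psi_j:=(\id\ot\eta_j)|_\cN$ are normal, $C\op$-bimodular and equivariant. The map $\id\ot m_j$ preserves $\cN_0$, and $\Psi_j=\Theta\circ(\id\ot m_j)$ on $\cN_0$. By Kaplansky's density theorem, $\|\Psi_j\|\cb\leq\|m_j\|\cb$. Also, $\Psi_j(\Phi(x))\to x$ for all $x\in M$. So every limit point of $(\Psi_j)$ in the pointwise weak$^*$ topology belongs to $\cF$.

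By compactness, $\kappa:=\inf\{\|\Psi\|\cb\mid\Psi\in\cF\}$ is attained. For unitaries $u,u'\in M$, the transformation
\[\Psi\mapsto u\,\Psi\bigl(\Phi(u^*)\,\cdot\,\Phi(u'^*)\bigr)\,u'\]
preserves $\cF$ and the cb-norm. By \cite{Co76}, $C$ is generated by an increasing sequence of finite dimensional unital subalgebras $C_n$. Average over $u,u'\in\mathcal{U}(C_n)$ and take a limit point in $n$. We get $\Psi\in\cF$ with $\|\Psi\|\cb=\kappa$ and $\Psi(\Phi(c)x\Phi(c'))=c\Psi(x)c'$ for all $x\in\cN$ and $c,c'\in\bigcup_nC_n$.

Extend $\Psi$ and $\beta_h$ to normal maps on $\cN^{**}$. Let $z\in\cN_0^{**}\subset\cN^{**}$ be the central support of $\Theta$. Then $\beta_h(z)=z$, and $\Theta$ identifies $z\cN_0^{**}$ with the type I factor $\B(\cH)$. Denoting its relative commutant in $z\cN^{**}z$ by $\cP$, we get
\[z\cN^{**}z=\B(\cH)\ovt\cP\quad\text{and}\quad\beta_h=\Ad w_h\ot\gamma_h\]
for automorphisms $\gamma_h$ of $\cP$. From now on, $\Psi$ denotes the restriction to $\B(\cH)\ovt\cP$. It is equivariant and $\Psi(x\ot1)=x$. By normality, it is bimodular over both $C$ and $C\op$. Lemma \ref{lem.factor} below gives a unital $*$-representation $\pi$ of $\B(\cH)\ovt\cP$ and operators $V_1,V_2$ of norm at most $\kappa^{1/2}$ such that
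\[\Psi=V_1^*\pi(\,\cdot\,)V_2\quad\text{and}\quad V_ix=\pi(x\ot1)V_i\quad\text{for all }x\in C\cup C\op.\]

Fix $h\in H$ and write $v:=v_h$. Define
\[V_\pm:=\tfrac12\bigl(V_2\pm\pi(v^*\ot1)V_2v\bigr).\]
Since $v$ normalizes $C$ and commutes with $C\op$, the operators $V_\pm$ also intertwine $C$ and $C\op$. By Lemma \ref{lem.relcom}, the operators $V_-^*V_-$ and $\Psi(1\ot y)$, $y\in\cP$, belong to $L^\infty(H)$. So do the operators
\[X(y):=\Psi(1\ot y)-\Psi(v^*\ot y)v=2V_1^*\pi(1\ot y)V_-.\]
The map on $\cN$ given by
\[x\mapsto V_1^*\pi(zxz)V_+=\tfrac12\bigl(\Psi(zxz)+\Psi(zx\Phi(v^*)z)v\bigr)\]
belongs to $\cF$. Hence $\|V_+\|^2\geq\kappa$. On the other hand, $V_+^*V_++V_-^*V_-\leq\kappa$. So for every $\eps>0$, there is a nonzero spectral projection $p\in L^\infty(H)$ of $V_-^*V_-$ with $\|V_-p\|\leq\eps$. Thus
\[\|X(y)p\|\leq2\eps\kappa^{1/2}\|y\|\quad\text{for all }y\in\cP.\]
Since $X(\gamma_k(y))=w_kX(y)w_k^*$ for all $k\in H$, the same estimate holds for every right translate $w_kpw_k^*$ of $p$. These translates have supremum $1$ and $L^\infty(H)$ is abelian. Therefore $\|X(y)\|\leq2\eps\kappa^{1/2}\|y\|$. As $\eps$ is arbitrary, $\Psi(v^*\ot y)=\Psi(1\ot y)v^*$.

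The same argument, applied to $\frac12(V_1\pm\pi(v\ot1)V_1v^*)$, gives $\Psi(v^*\ot y)=v^*\Psi(1\ot y)$. So the function $\Psi(1\ot y)\in L^\infty(H)$ commutes with all $v_h$ and is constant. This means that $\mu(y):=\Psi(1\ot y)$ is a normal functional on $\cP$, with $\mu(1)=1$ and $\mu\circ\gamma_h=\mu$. Then $\varphi:=|\mu|/\|\mu\|$ is a $\gamma$-invariant normal state. Denoting vector states by $\omega_\zeta$, define $\omega(x):=(\omega_\zeta\ot\varphi)(zxz)$. Both $\omega(\beta_h(x))$ and $\omega(a_h^*xa_h)$ equal $(\omega_{w_h^*\zeta}\ot\varphi)(zxz)$. This proves Claim 1.

\medskip
Approximating $\omega$ by normal states and taking convex combinations, we find a net of normal states $\omega_n$ on $\cN$ such that $\omega_n\to\omega$ weakly$^*$ and $\|\omega_n\circ\beta_h-\omega_n(a_h^*\,\cdot\,a_h)\|\to0$ for every $h$. Let $\xi_n$ be the corresponding vectors in the positive cone of $L^2(\cN)=L^2(G,L^2(D))$. Let $Z_h$ be the canonical implementation of $\beta_h$. By the Powers-St{\o}rmer inequality, $\|Z_h^*\xi_n-a_h\xi_na_h^*\|\to0$.

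Let $\cL$ be the Hilbert space ultrapower of $L^2(\cN)$ along a cofinal ultrafilter. Every bounded operator on $L^2(\cN)$ acts on $\cL$. The vector $\xi:=(\xi_n)\in\cL$ satisfies $Z_h^*\xi=a_h\xi a_h^*$. It implements the pure state $\omega|_{\cN_0}$ for both the left and the right action of $\cN_0$. By purity, $\langle x\xi y,\xi\rangle=\omega(x)\omega(y)$ for all $x,y\in\cN_0$. So
\[x\xi y^*\mapsto\Theta(x)\zeta\ot\overline{\Theta(y)\zeta}\]
identifies $\cL_1:=\overline{\operatorname{span}}\,\cN_0\xi\cN_0$ with $\cH\ot\overline\cH$. The equality
\[Z_h^*(x\xi y^*)=\beta_h^{-1}(x)a_h\,\xi\,\bigl(\beta_h^{-1}(y)a_h\bigr)^*\]
shows that $Z_h\cL_1=\cL_1$ and that $Z_h$ acts on $\cL_1$ as $w_h\ot\overline{w_h}$. By (P2), the algebra $C_b(G)$ acts on $\cL$ and commutes with all $Z_h$ and with the left and right action of $D$.

\medskip
\noindent\textbf{Claim 2.} \emph{There is an $f\in C_0(G)$ with $f\xi\neq0$.}
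\medskip

Assume the contrary. The closed subspace of vectors annihilated by $C_0(G)$ is invariant under left and right multiplication by $D_0$ and the $\Phi(u_g)$. Since $D_0$ and the $u_g$ generate $\B(\cH)$ as a von Neumann algebra, this subspace contains $\cL_1$.

Let $Q$ be the projection onto $\cL_1$. It commutes with all $Z_h$ and with the left and right action of $\cN_0$. Take $f\in\cS(G)$. Since $C_0(G)\cL_1=\{0\}$, the operator $QfQ$ commutes with right multiplication by $\Phi(u_g)$. It also commutes with right multiplication by $D_0$. Hence $QfQ=\theta(f)\ot1$ for some $\theta(f)\in\B(\cH)$. This operator $\theta(f)$ commutes with $D_0$ and with all $w_h$. Since $C\op$ and the $w_h$ generate $M\op$, we get $\theta(f)\in B'\cap M=\C1$. So $\theta$ is a state on $\cS(G)$. It is left invariant, because left multiplication by $\Phi(u_g)$ implements left translation. This contradicts proper proximality and proves Claim 2.

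\medskip
From now on we only use the left action, and we identify $\overline{\cN_0\xi}$ with $\cH$. Let $\cY$ be the closed linear span of $C_0(G)\cH$ in $\cL$. It is invariant under $C_0(G)$, $D_0$ and the $\Phi(u_g)$. Every $f\in C_0(G)$ defines a $D_0$-modular map $\cH\to\cY$. So the representation of $D_0$ on $\cY$ extends to a normal representation of $D$. The restrictions $U_g$ of $\Phi(u_g)$ to $\cY$ form a continuous representation, because $\Phi(u_g)f\eta=f(g^{-1}\,\cdot\,)u_g\eta$ for $\eta\in\cH$.

We apply the nondegenerate representation of $C_0(G)$ on $\cY$ to the first leg of $W$. This gives a unitary on $\cY\ot L^2(G)$ that commutes with $D\ot1$ and conjugates $U_g\ot1$ to $U_g\ot\lambda_g$. By (P1), the covariant representation on $\cY$ therefore extends to a normal representation of $D\rtimes G=\cN$.

An approximate unit of $C_0(G)$ converges strongly on $\cL$ to a projection that commutes with $D_0$ and the $\Phi(u_g)$. This projection maps $\cH$ into $\cY$, and it is nonzero on $\cH$ by Claim 2. Since $\cY$ is a normal representation of $\cN$, it embeds into a multiple of the faithful representation $\cH\ot L^2(G)$. Altogether, we find a nonzero operator $\cH\to\cH\ot L^2(G)$ that intertwines $D_0$ with $D_0\ot1$ and $u_g$ with $\Phi(u_g)$. This is an $M$-$C$-bimodular operator $L^2(M)\to\cH^G_\lambda$. Passing to contragredients and using Lemma \ref{lem.bim}, we obtain the theorem.
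\end{proof}

The proof used the following known module version of the factorization theorem for completely bounded maps, see \cite[Chapter 8]{Pa02}.

\begin{lemma}\label{lem.factor}
Let $A_0\subset A$ be a unital inclusion of C$^*$-algebras, with $A_0$ represented unitally on $\cH$. Let $\Psi:A\to\B(\cH)$ be $A_0$-bimodular with $\|\Psi\|\cb\leq\kappa$. Then $\Psi=V_1^*\pi(\,\cdot\,)V_2$ for a unital $*$-representation $\pi$ of $A$ and operators $V_i$ with $\|V_i\|^2\leq\kappa$ and $V_ia=\pi(a)V_i$ for all $a\in A_0$.
\end{lemma}
\begin{proof}
We may assume that $\kappa=1$. Consider the map
\[\begin{pmatrix}a&x\\y^*&b\end{pmatrix}\mapsto\begin{pmatrix}a&\Psi(x)\\\Psi(y)^*&b\end{pmatrix},\qquad a,b\in A_0,\ x,y\in A.\]
It is unital and completely positive, as one sees by conjugating a positive element with $(a+\eps)^{-1/2}\oplus(b+\eps)^{-1/2}$. Extend it to $M_2(A)$ by Arveson's theorem and take a Stinespring dilation $\id\ot\pi$. The map is multiplicative on $A_0\oplus A_0$. So the Stinespring isometry intertwines $A_0\oplus A_0$ and has the form $V_1\oplus V_2$.
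\end{proof}

\section{Recovering the group from its bimodules}\label{sec.recover}

Throughout this section, $M=B\rtimes G=C\rtimes H$ and both actions are strictly outer. We make no amenability assumptions. The maps $\Phi_\pi$ and $\Phi$ refer to $B\rtimes G$, and $\Phi^\delta$ refers to $C\rtimes H$.

For a unitary representation $\pi$ of $G$, let $\cV_\pi$ be the space of bounded $C$-$M$-bimodular operators $L^2(M)\to\cH^G_\pi$. Equivalently,
\[\cV_\pi=\{V\in M\ovt\B(\C,\cK_\pi)\mid\Phi_\pi(c)V=Vc\text{ for all }c\in C\}.\]
For $V,V'\in\cV_\pi$ we have $V'^*V\in C'\cap M=\C1$. This turns $\cV_\pi$ into a separable Hilbert space. The formula $\sigma_\pi(h)V:=\Phi_\pi(v_h)Vv_h^*$ defines a continuous unitary representation of $H$ on $\cV_\pi$, and
\begin{equation}\label{eq.iso}
\cH^H_{\sigma_\pi}\to\cH^G_\pi:\xi\ot V\mapsto V\xi
\end{equation}
is an $M$-$M$-bimodular isometry. By Lemma \ref{lem.bim}, its range is $L^2(M)\ot\cK_\pi^0$ for a $G$-invariant subspace $\cK_\pi^0\subset\cK_\pi$. We call $\cK_\pi^0$ the \emph{inner part} of $\pi$, and we call $\pi$ \emph{inner} if $\cK_\pi^0=\cK_\pi$.

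Thus $\pi$ is inner if and only if $\cH^G_\pi\cong\cH^H_\sigma$ for some representation $\sigma$ of $H$. By Lemma \ref{lem.bim}, tensor products and conjugates of inner representations are inner. Every $T\in\Hom_G(\pi,\pi')$ defines an operator
\[F(T):\cV_\pi\to\cV_{\pi'}:V\mapsto(1\ot T)V.\]
In particular, $T$ maps $\cK^0_\pi$ into $\cK^0_{\pi'}$.

\begin{theorem}\label{thm.recover}
Assume that $G$ has no nontrivial abelian normal subgroup and that $G$ acts faithfully on the inner part of $\lambda$. Then there are a continuous homomorphism $\delta:H\to G$ with dense range and a unitary $U\in M\ovt L(G)$ such that
\[U^*\Phi(x)U=\Phi^\delta(x)\ \text{ for all }x\in M,\qquad U^*\Ind_{\id}(B)U=\Ind_\delta(C).\]
\end{theorem}
\begin{proof}
\textbf{Claim 1.} \emph{The representation $\lambda$ is inner.}
\medskip

Let $\pi_0$ be the subrepresentation on $\cK_\lambda^0$, and let $\pi$ be $\pi_0$ or $\overline{\pi_0}$. The unitary $W_\pi^*$ intertwines $\lambda\ot\pi$ with the multiple $\lambda\ot1$ of $\lambda$. Since $\pi_0\ot\pi$ is inner, $W_\pi^*$ maps $\cK_\lambda^0\ot\cK_\pi$ into the inner part of $\lambda\ot1$, which is again $\cK_\lambda^0\ot\cK_\pi$. Taking slices, we see that $\cK_\lambda^0$ is invariant under multiplication by the coefficients of $\pi_0$ and by their complex conjugates. These functions separate the points of $G$, so they generate $L^\infty(G)$. The nonzero subspace $\cK_\lambda^0$ is thus invariant under $L^\infty(G)$ and $\lambda(G)$. Hence it equals $L^2(G)$, which proves Claim 1.

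\medskip
For inner $\pi$ and $\pi'$, consider the map
\[\cV_\pi\ot\cV_{\pi'}\to\cV_{\pi\ot\pi'}:V\ot V'\mapsto(\Phi_\pi\ot\id)(V')V.\]
It is isometric. It is also surjective, because the range projections of an orthonormal basis of $\cV_\pi$ have sum $1$, and similarly for $\pi'$. We use it to identify the two spaces. These identifications are associative, and they give
\[\sigma_{\pi\ot\pi'}=\sigma_\pi\ot\sigma_{\pi'}\quad\text{and}\quad F(T\ot T')=F(T)\ot F(T').\]
By \eqref{eq.iso} and Lemma \ref{lem.bim}, applied to both crossed products,
\begin{equation}\label{eq.ff}
F:\Hom_G(\pi,\pi')\to\Hom_H(\sigma_\pi,\sigma_{\pi'})\quad\text{is bijective.}
\end{equation}
If $G$ acts trivially on $\cK_\pi$, then $\cV_\pi=\cK_\pi$, and $F$ is the identity on operators between such spaces. Denote every flip map by $\Sigma$. If one of $\pi,\pi'$ is a multiple of the trivial representation, the definitions show that $F$ sends the flip on $\cK_\pi\ot\cK_{\pi'}$ to the flip on $\cV_\pi\ot\cV_{\pi'}$.

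\medskip
\noindent\textbf{Claim 2.} \emph{We also have $F(\Sigma)=\Sigma$ when $\pi=\pi'=\lambda$.}
\medskip

For inner $\pi$ and $\pi'$, the flip on $\cV_\pi\ot\cV_{\pi'}$ is $H$-equivariant. By \eqref{eq.ff}, it equals $F(c_{\pi,\pi'})$ for a unique unitary $c_{\pi,\pi'}\in\Hom_G(\pi\ot\pi',\pi'\ot\pi)$. These unitaries are natural in $\pi$ and $\pi'$. Like the flips, they satisfy
\[c_{\pi\ot\pi',\pi''}=(c_{\pi,\pi''}\ot1)(1\ot c_{\pi',\pi''}),\qquad c_{\pi,\pi'\ot\pi''}=(1\ot c_{\pi,\pi''})(c_{\pi,\pi'}\ot1).\]
Put $\cR:=\Sigma c_{\lambda,\lambda}$. By naturality, $\cR$ commutes with all $\rho_g\ot\rho_{g'}$, so $\cR\in L(G)\ovt L(G)$. Again by naturality, $\Sigma c_{\pi,\pi'}=(\pi\ot\pi')(\cR)$ whenever $\pi$ and $\pi'$ are equivalent with multiples of $\lambda$. The two displayed relations become
\[(\Delta\ot\id)(\cR)=\cR_{13}\cR_{23}\quad\text{and}\quad(\id\ot\Delta)(\cR)=\cR_{13}\cR_{12}.\]
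Since $\Delta$ is cocommutative, $\cR_{13}$ commutes with $\cR_{23}$ and with $\cR_{12}$, and hence also with their adjoints. So the von Neumann algebras $A_1$ and $A_2$ generated by the first and the second leg of $\cR$ are abelian.

View $\cR$ as a measurable field of unitaries $\cR_t\in A_1$ over the spectrum of $A_2$. For a.e.\ $t$ we have $\Delta(\cR_t)=\cR_t\ot\cR_t$. So $\cR_t\in\lambda(S)$, where $S$ is the abelian subgroup $\{g\in G\mid\lambda_g\in A_1\}$. Since $\cR$ commutes with $\lambda_g\ot\lambda_g$, the algebra $A_1$ is normalized by $\lambda(G)$. Hence $S$ is normal and therefore trivial. We conclude that $\cR=1$, which proves Claim 2.

\medskip
Write $\cV:=\cV_\lambda$.

\medskip
\noindent\textbf{Claim 3.} \emph{There is a unitary $U\in M\ovt L(G)$ with $\Phi(c)=U(c\ot1)U^*$ for all $c\in C$ and}
\begin{equation}\label{eq.cocycle}
(\Phi\ot\id)(U)\,U_{12}=W_{23}U_{12}W_{23}^*=(\id\ot\Delta)(U).
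\end{equation}

Let $\epsilon$ be the trivial representation of $G$ on $L^2(G)$. Then $W\in\Hom_G(\lambda\ot\epsilon,\lambda\ot\lambda)$, and we get a unitary
\[\cG:=F(W):\cV\ot L^2(G)\to\cV\ot\cV.\]
We have the identities
\[W_{12}W_{13}=W_{13}W_{12},\qquad W_{12}W_{13}W_{23}=W_{23}W_{12},\qquad W(1\ot\rho_g)=(1\ot\rho_g)W.\]
Read the first two as equalities of intertwiners $\lambda\ot\epsilon\ot\epsilon\to\lambda\ot\lambda\ot\lambda$, and the third as an equality of intertwiners $\lambda\ot\epsilon\to\lambda\ot\lambda$. On the left hand sides, $W_{23}$ and $\rho_g$ then act on trivial representations. We have $W_{13}=\Sigma_{23}W_{12}\Sigma_{23}$, and $F$ preserves all the flips involved, by Claim 2 and the observation preceding it. Applying $F$ gives
\[\cG_{12}\cG_{13}=\cG_{13}\cG_{12},\qquad\cG_{12}\cG_{13}W_{23}=\cG_{23}\cG_{12},\qquad\cG(1\ot\rho_g)=(1\ot F(\rho_g))\cG.\]
The first equality also implies that $\cG_{13}^*\cG_{12}=\cG_{12}\cG_{13}^*$. So the first leg of $\cG$ generates an abelian von Neumann subalgebra of $\B(\cV)$. Over its spectrum, $\cG$ is a measurable field of unitaries $L^2(G)\to\cV$. Almost every fiber $\theta$ of this field satisfies
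\[(\theta\ot\theta)W=\cG(\theta\ot1)\quad\text{and}\quad\theta\rho_g=F(\rho_g)\theta,\]
for all $g$ in a fixed countable dense subset of $G$. Choose such a $\theta$.

Define $U$ on $L^2(M)\ot L^2(G)$ by $U(\xi\ot\eta):=\theta(\eta)\xi$. By Claim 1, $U$ is a unitary in $M\ovt\B(L^2(G))$, and $\Phi(c)U=U(c\ot1)$ for $c\in C$. The second property of $\theta$ says that $U$ commutes with $1\ot\rho_g$, so $U\in M\ovt L(G)$. For $\eta,\eta'\in L^2(G)$ and $\xi\in L^2(M)$, our identifications give
\begin{align*}
(\theta(\eta)\ot\theta(\eta'))\,\xi&=(\Phi\ot\id)(U)\,U_{12}(\xi\ot\eta\ot\eta'),\\
\bigl(\cG(\theta(\eta)\ot\eta')\bigr)\,\xi&=W_{23}U_{12}(\xi\ot\eta\ot\eta').
\end{align*}
So the first property of $\theta$ says that $(\Phi\ot\id)(U)U_{12}W_{23}=W_{23}U_{12}$. This proves Claim 3.

\medskip
Put $\Phi'(x):=U^*\Phi(x)U$. By \eqref{eq.cocycle}, we have $(\Phi'\ot\id)\Phi'=(\id\ot\Delta)\Phi'$. Since $\Phi'(c)=c\ot1$ for $c\in C$, the unitary $\Phi'(v_h)(v_h^*\ot1)$ commutes with $C\ot1$. Hence $\Phi'(v_h)=v_h\ot y_h$ for a unitary $y_h\in L(G)$, and $\Delta(y_h)=y_h\ot y_h$. So $y_h=\lambda_{\delta(h)}$ for a continuous homomorphism $\delta:H\to G$, and $\Phi'=\Phi^\delta$.

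By Lemma \ref{lem.bim}, the relative commutants of $\Phi(M)$ and $\Phi^\delta(M)$ in $M\ovt\B(L^2(G))$ are $1\ot\lambda(G)'$ and $1\ot\lambda(\delta(H))'$. Since $U$ commutes with the first one, they are equal. So every left $\delta(H)$-invariant function in $L^\infty(G)$ is constant, and $\delta(H)$ is dense.

Finally, \eqref{eq.cocycle} can be rewritten in the two forms
\[U_{12}W_{23}^*U_{12}^*=W_{23}^*(\Phi\ot\id)(U),\qquad U_{12}^*W_{23}^*U_{12}=W_{23}^*(\Phi^\delta\ot\id)(U^*).\]
Slicing the third leg gives $U(1\ot L^\infty(G))U^*\subset\Ind_{\id}(B)$ and $U^*(1\ot L^\infty(G))U\subset\Ind_\delta(C)$. Therefore $U^*\Ind_{\id}(B)U=\Ind_\delta(C)$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm.A}]
Stably cocycle conjugate actions have stably isomorphic crossed products. Together with (P3), this gives the `if' part of both statements. For the converse, we replace $B$ and $C$ by their tensor products with $\B(\ell^2(\N))$ and assume that $M=B\rtimes G=C\rtimes H$.

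By Theorem \ref{thm.inter}, the inner part of the regular representation $\lambda_G$ is nonzero. Its coefficients vanish at infinity. So its kernel is a compact normal subgroup of $G$, and hence trivial. Theorem \ref{thm.recover} now provides $\delta$ and $U$. As $U$ commutes with $1\ot\rho_g$, the isomorphism $\Ad U^*:\Ind_{\id}(B)\to\Ind_\delta(C)$ is $G$-equivariant. By (P3), this proves statement 1.

Now assume that $H\in\cC$. The unitary $U$ shows that $\cH^G_{\lambda_G}\cong\cH^H_{\lambda_G\circ\delta}$. By symmetry, $\cH^H_{\lambda_H}\cong\cH^G_\pi$ for some representation $\pi$ of $G$. Taking the Connes tensor product of the two isomorphisms, we get
\[\cH^G_{\lambda_G\ot\pi}\cong\cH^H_{(\lambda_G\circ\delta)\ot\lambda_H}.\]
The left hand side is a multiple of $\cH^G_{\lambda_G}\cong\cH^H_{\lambda_G\circ\delta}$, and the right hand side is a multiple of $\cH^H_{\lambda_H}$. By Lemma \ref{lem.bim}, the representations $\lambda_G\circ\delta$ and $\lambda_H$ are quasi-equivalent. So $\delta$ is injective, and the coefficients of $\lambda_G\circ\delta$ vanish at infinity, which means that $\delta$ is proper. Having dense range, $\delta$ is an isomorphism of topological groups. Statement 2 now follows from (P3).
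\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.B}]
Take $\delta$ as in Theorem \ref{thm.A}. Then $\Ind_\delta(C)$ is amenable. So there is a conditional expectation of $(C\ovt L^\infty(G\times H))\rtimes H$ onto $\Ind_\delta(C)$, where $H$ acts diagonally by left translation. By Lemma \ref{lem.relcom}, it restricts to an $H$-equivariant conditional expectation
\[E:L^\infty(G\times H)\to L^\infty(G).\]
Composing $E|_{L^\infty(H)}$ with any state gives a mean on $L^\infty(H)$ that is invariant under $N:=\ker\delta$. So $N$ is amenable.

The group $H/N$ embeds continuously into a Lie group, so it is a Lie group. Let $G_1$ be the image of its identity component. The Lie algebra of $G_1$ is invariant under the dense subgroup $\delta(H)$, so it is an ideal. Hence $G=G_1\times G_2$, where $G_2$ is the product of the remaining simple factors. The subgroup $H_1:=\delta^{-1}(G_1)$ is open and normal, and $\Gamma:=H/H_1$ is a countable dense subgroup of $G_2$.

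The map $E$ sends $H_1$-invariant functions to $G_1$-invariant functions. So it restricts to a $\Gamma$-equivariant conditional expectation $L^\infty(G_2\times\Gamma)\to L^\infty(G_2)$. By \cite{AEG94}, the translation action $\Gamma\actson G_2$ is amenable. Zimmer \cite{Zi87} proved that if a countable dense subgroup of a connected Lie group acts amenably by translation, then the Lie group is solvable. So $G_2$ is trivial and $H/N\cong G$. Since $G$ has trivial amenable radical, $N$ is the amenable radical of $H$. If $N$ is trivial, then $\delta$ is an isomorphism and we apply (P3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
Statement 2 is the combination of Lemma \ref{lem.hecke} and Theorem \ref{thm.A}.(2).

For statement 1, write $(G,K):=(G_1,K_1)$ and $(H,L):=(G_2,K_2)$. By Lemma \ref{lem.hecke}, we may assume that
\[M=B\rtimes G=C\rtimes H\quad\text{and}\quad N:=B\rtimes K=C\rtimes L,\]
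where both actions are strictly outer. Since $C\subset B\rtimes K$, the operator $\xi\mapsto\xi\ot1_K$ belongs to $\cV_\lambda$. So the inner part of $\lambda$ contains $\ell^2(G/K)$, on which $G$ acts faithfully. Take $\delta$ and $U$ as in Theorem \ref{thm.recover}.

Let $e\in\Ind_{\id}(B)$ be the projection $1\ot1_K$. Denote by $E_N$ the faithful normal conditional expectation of $M$ onto $N$ given by $E_N(bu_g)=1_K(g)bu_g$. Then $e$ commutes with $\Phi(N)$ and $e\Phi(x)e=\Phi(E_N(x))e$ for all $x\in M$. Since $N$ is a factor and $E_N$ is faithful, it follows that
\begin{equation}\label{eq.N}
N=\{x\in M\mid\Phi(x)e=e\Phi(x)\}.
\end{equation}
In particular, $U^*eU\in\Ind_\delta(C)$ commutes with $C\ot1$. By Lemma \ref{lem.relcom}, we have $U^*eU=1\ot1_X$ for a nonnegligible set $X\subset G$. Since $U$ commutes with right translations, $X$ is right $K$-invariant and $X\cap Xg$ is negligible for $g\notin K$. So $X=g_0K$ for some $g_0\in G$.

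We have $v_h\in N$ if and only if $h\in L$. By \eqref{eq.N}, this happens if and only if $\lambda_{\delta(h)}$ commutes with $1_{g_0K}$. So $\delta_0:=g_0^{-1}\delta(\,\cdot\,)g_0$ satisfies $\delta_0^{-1}(K)=L$. Then $\delta_0(L)$ is compact and dense in $K$, hence equal to $K$. The range of $\delta_0$ is thus open and dense, so $\delta_0$ is surjective. Its kernel is a normal subgroup of $H$ contained in $L$, so it is trivial. Therefore $\delta_0$ is an isomorphism $(H,L)\cong(G,K)$.
\end{proof}

\section{Two comments on the assumptions}

Our first comment is that the homomorphism $\delta$ in Theorem \ref{thm.A}.(1) need not be injective or surjective. Let $N$ be an amenable group, and let $G$ and $N$ act strictly outerly on $R$. Then $(R\ovt R)\rtimes(G\times N)$ is also the crossed product of the amenable factor $R\ovt(R\rtimes N)$ by a strictly outer action of $G$. So the amenable radical in Corollary \ref{cor.B} cannot be recovered. Next, take an outer action of $\BS(n,m)$ on $R$, with $2\leq n<|m|$. By Lemma \ref{lem.hecke}, the factor $R\rtimes\BS(n,m)$ is stably isomorphic with a strictly outer crossed product of an amenable factor by the completion of $\BS(n,m)$. That completion is uncountable, so Corollary \ref{cor.B} does not extend to all groups in $\cC$.

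Our second comment is that neither aperiodicity nor the condition on abelian normal subgroups can be left out of Theorem \ref{thm.C}. Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel \cite{GPTTW26} proved that the groups $\BS(n,m)$ with $2\leq n<|m|$ are all measure equivalent. Any two of them therefore have free ergodic probability measure preserving actions with stably isomorphic crossed products, although their completions are in general not isomorphic. As for abelian normal subgroups, Kodiyalam and Sunder \cite{KS00} found two nonisomorphic subgroups $\Lambda_1,\Lambda_2$ of the symmetric group $S_4$, both with trivial core, for which the subfactors $R\rtimes\Lambda_i\subset R\rtimes S_4$ are isomorphic. These pairs are their own Schlichting completions, and outer actions on $R$ are aperiodic. So the conclusion of Theorem \ref{thm.C}.(1) can fail in the presence of an abelian normal subgroup.

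\end{document}
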